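\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\def\G{{\mathcal G}}
\def\LL{{\mathcal L}}
\def\cS{{\mathcal S}}
\def\T{{\mathcal T}}
\def\W{{\mathcal W}}
\def\DD{{\mathbb D}}
\def\ZZ{{\mathbb Z}}
\def\eps{\varepsilon}
\def\one{{\mathbf 1}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}{Definition}
\newtheorem{introthm}{Theorem}

\title[Ergodic Theorems for Groups of Divergence Type]{Pointwise and Ratio Ergodic Theorems for Groups of Divergence Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct local Markov codings for non-elementary discrete groups of isometries of proper CAT$(-1)$ spaces, and deduce that averages weighted by the Poincar\'e series satisfy the pointwise ergodic theorem in $L_1$ exactly when the group is of divergence type. The group may be infinitely generated and its Bowen--Margulis--Sullivan measure may be infinite. We also prove a ratio ergodic theorem for actions preserving an infinite measure.\\
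{\bf MSC classification: 37A30, 37A40, 20H10, 37D40}\\
{\bf Keywords: Ergodic theorem, Poincar\'e series, divergence type}
\end{abstract}

\maketitle

\section{Introduction}
\subsection{An ergodic theorem for recurrent surfaces}
Let $\Gamma$ be a non-elementary Fuchsian group acting on the disk $\DD$, not necessarily finitely generated. For $g\in\Gamma$ write $|g|$ for the hyperbolic distance from $0$ to $g(0)$, and suppose that
$$
P_R=\sum_{|g|\le R}e^{-|g|}\to\infty\qquad\text{as } R\to\infty .
$$
Equivalently, Brownian motion on $\DD/\Gamma$ is recurrent. Besides the surfaces of finite area, this covers many surfaces of infinite type, such as the $\ZZ$-covers and $\ZZ^2$-covers of a closed surface~\cite{Rees}. For these groups our results read as follows.

\begin{introthm}\label{surfaces}
For every ergodic measure-preserving action of $\Gamma$ on a probability space $(X,\mu)$ and every $f\in L_1(X,\mu)$,
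$$
\frac1{P_R}\sum_{|g|\le R}e^{-|g|}f(gx)\to\int_X f\,d\mu
$$
almost everywhere and in $L_1(X,\mu)$ as $R\to\infty$.
\end{introthm}

The general statements are Theorems~\ref{ratio} and~\ref{pointwise} in Section~\ref{sec:final}. They concern any non-elementary discrete group acting on a proper CAT$(-1)$ space with finite critical exponent $\delta$, the weights being $e^{-\delta|g|}$. Theorem~\ref{pointwise} says that the conclusion above holds if and only if the group is of divergence type, and adds a weak type $(1,1)$ maximal inequality. It is deduced from Theorem~\ref{ratio}, which allows $\mu$ to be infinite: either the weighted series converges for every integrable function, or Hopf's ratio theorem holds. One cannot dispense with the weights. In Section~\ref{sec:balls} we give a Fuchsian group of divergence type whose uniform ball averages diverge in an action on two points.

The problem of finding geometric averages which satisfy an ergodic theorem on a non-amenable group goes back to Arnold and Krylov~\cite{AK}; see the survey~\cite{Nevo}. Ces\`aro means of word spheres converge for $L_1$ functions on free groups~\cite{NS} and, for suitable generators, on finitely generated Fuchsian groups~\cite{BS}. Under stronger integrability assumptions there are theorems for lattices~\cite{GN}, for word hyperbolic groups~\cite{BN1}, and for spheres in finitely generated Fuchsian groups without Ces\`aro averaging~\cite{BKS}. For spheres in free groups $L_1$ does not suffice~\cite{Tao}. In infinite measure, the ratio theorem fails along balls in free groups~\cite{Ho}, while a version in which the averaging sets depend on a boundary point is proved in~\cite{BN2}. To our knowledge, no pointwise theorem for geometric averages was known for general groups of divergence type, even for bounded functions and recurrent surfaces. The truncated Poincar\'e series appears as a normalising sequence for the geodesic flow in the work of Aaronson and Sullivan~\cite{AS}.

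We use the technique of Grigorchuk~\cite{Gri} and Bufetov~\cite{Buf}, applied to Fuchsian groups in~\cite{BS}, in which sums over a group are expressed through powers of one operator attached to a Markov coding. Since no finite coding is available here, we code one sector of the group at a time, using a countable alphabet. The construction adapts the ``nice sets'' of Rivera-Letelier~\cite{RL} from the iteration of rational maps.

\subsection{Ergodic theorems for positive contractions}
Let $(\Omega,m)$ be a $\sigma$-finite measure space and let $Q$ be a positive linear contraction of $L_1(\Omega,m)$. Write $Q_N=\sum_{n=0}^{N-1}Q^n$. The following two facts are due to Hopf, see~\cite[Chapter 3]{Kr}.

\begin{prop}\label{hopf}
{\rm (i)} There is a set $\Omega_c\subset\Omega$, the conservative part, such that for every integrable $F\ge0$ the sum $\sum_{n\ge0} Q^nF$ is almost everywhere $0$ or $\infty$ on $\Omega_c$, and almost everywhere finite off $\Omega_c$.

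{\rm (ii)} Let $F,H\ge0$ be integrable, let $t>0$, and let $B$ be the set on which $Q_NF>tQ_NH$ for some $N$. Then $\int_BH\,dm\le t^{-1}\int F\,dm$.
\end{prop}

\begin{definition}
The transfer operator of a non-singular map $\Phi\colon\Omega\to\Omega$ is the positive contraction $Q$ determined by $\int_BQF\,dm=\int_{\Phi^{-1}B}F\,dm$ for all measurable $B$.
\end{definition}

We need the Chacon--Ornstein theorem~\cite{CO}, with its limit identified, only for transfer operators; see~\cite[Chapter 3]{Kr} or~\cite[Section 2.2]{Aa}.

\begin{prop}\label{chacon}
Let $Q$ be the transfer operator of $\Phi$, and let $H\ge0$ be an integrable function with $Q_NH\to\infty$ almost everywhere. For each $F\in L_1(\Omega,m)$, the ratio $Q_NF/Q_NH$ converges almost everywhere to a finite $\Phi$-invariant function $q$. This function is characterised by $\int_BqH\,dm=\int_BF\,dm$ for all $\Phi$-invariant sets $B$.
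\end{prop}

Taking $F=QH$ gives $q=1$, so that $Q_{N+1}H/Q_NH\to1$ almost everywhere.

\section{Markov Maps for Discrete Groups}

Let $Y$ be a proper CAT$(-1)$ space with basepoint $o$ and compactification $Z=Y\cup\partial Y$. The Gromov product $(y|z)=\frac12(d(o,y)+d(o,z)-d(y,z))$ extends continuously to $Z\times Z$, and
$$
\rho(y,z)=e^{-(y|z)}\le 1
$$
satisfies the triangle inequality on $Z$, see~\cite{Bou,DSU,NiS}. On $\partial Y$ it is a metric, whereas $\rho(y,y)=e^{-d(o,y)}$ for $y\in Y$. For $\xi\in\partial Y$ the sets $\{z\in Z:\rho(z,\xi)<t\}$ form a base of neighbourhoods of $\xi$.

Let $\Gamma$ be a non-elementary discrete group of isometries of $Y$, with identity $e$ and limit set $\Lambda$. For $g\in\Gamma$ and $\eta\in\partial Y$ put
$$
|g|=d(o,go),\qquad g^+=go,\qquad g^-=g^{-1}o,\qquad |g'(\eta)|=\frac{e^{-|g|}}{\rho(\eta,g^-)^2}.
$$
The quantity $-\log|g'(\eta)|$ is the Busemann cocycle, so $|g'|$ obeys the chain rule. Expanding the Gromov products gives, for $y,z\in Z$,
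\begin{equation}\label{move}
\rho(gy,gz)=\frac{e^{-|g|}\rho(y,z)}{\rho(y,g^-)\rho(z,g^-)},\qquad
\rho(gy,g^+)=\frac{e^{-|g|}}{\rho(y,g^-)} .
\end{equation}

We shall use the following standard facts, see~\cite{DSU,Rob}. The set $\Lambda$ is perfect and $\Gamma$ acts on it minimally. The pairs of fixed points of loxodromic elements are dense in $\Lambda\times\Lambda$. Only finitely many elements of $\Gamma$ fix three given distinct points of $\partial Y$.

The critical exponent $\delta$ is the abscissa of convergence of the Poincar\'e series $\sum_g e^{-t|g|}$. It is positive, and we assume throughout that it is finite. The group is of \emph{divergence type} if the series diverges at $t=\delta$. Whatever the type, Patterson's construction~\cite{Pat,Sul,Rob} gives a probability measure $\nu$ with support $\Lambda$ such that
\begin{equation}\label{conformal}
\nu(gB)=\int_B|g'|^\delta\,d\nu
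\end{equation}
for all $g\in\Gamma$ and all Borel sets $B\subset\Lambda$.

We assume for the present that $\Gamma$ acts faithfully on $\Lambda$, as every non-elementary Fuchsian group does. This assumption is removed in Section~\ref{sec:kernel}.

\begin{lemma}\label{free}
The points with trivial stabiliser are dense in $\Lambda$.
\end{lemma}
\begin{proof}
By Baire's theorem it is enough to show that an element $g$ which fixes a non-empty open set $O\subset\Lambda$ pointwise is trivial. Take a loxodromic $w$ with both fixed points in $O$. Each point of $\Lambda$ is fixed by $w^{-n}gw^n$ for all large $n$. Applying this to three points, we see that the sequence $w^{-n}gw^n$ takes finitely many values. A value taken infinitely often fixes all of $\Lambda$, so $g=e$.
\end{proof}

\subsection{The coding}\label{sec:coding}
Fix a point $a\in\Lambda$ with trivial stabiliser and a non-empty closed set $A\subset\Lambda$ not containing $a$. Put
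$$
\theta=\tfrac13\rho(a,A),\qquad A^t=\{z\in Z:\rho(z,A)<t\},
$$
and let $0<\eps\le\theta/8$. The next proposition produces a free semigroup which contains \emph{every} element of a prescribed sector of $\Gamma$, and lies in a slightly larger sector.

\begin{prop}\label{coding}
There exist an open neighbourhood $U$ of $a$ in $\Lambda$, on which $\rho(a,\cdot)<2\eps$, and a set $\cS\subset\Gamma$ with the following properties. Here $\Sigma$ denotes the semigroup generated by $\cS$ and $e$.
\begin{enumerate}
\item The sets $sU$, $s\in\cS$, are pairwise disjoint subsets of $U$, and $|s'|\le1/4$ on $U$.
\item If $g\in\Gamma$, $g^-\in A^{2\eps}$ and $gU\cap U\ne\emptyset$, then $g\in\Sigma$.
\item If $g\in\Sigma$ and $g\ne e$, then $g^-\in A^{4\eps}$.
\item The set $\cS$ generates $\Gamma$ as a group.
\end{enumerate}
\end{prop}

The proof needs two lemmas. Define $\ell$ by $2e^{-\ell/2}=\eps$, and note that $2\log(4/\theta)\le\ell-2$. Let $D$ and $D'$ be the open balls in $\Lambda$ with centre $a$ and radii $r$ and $2r$. Since $a$ has trivial stabiliser, we can choose $r\le\eps$ so small that
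\begin{equation}\label{noreturn}
g\ne e,\quad gD'\cap D'\ne\emptyset\quad\Longrightarrow\quad |g|>\ell .
\end{equation}
Set
$$
\W=\{g\ne e:\ gD'\cap D'\ne\emptyset,\ \ \rho(a,g^-)\ge\theta-2e^{-|g|/2}\}.
$$
If $g\in\W$ and $y\in D'$, then $\rho(y,g^-)\ge\theta-3\eps\ge\theta/2$. Hence
\begin{equation}\label{contract}
|g'(y)|\le4\theta^{-2}e^{-\ell}\le1/4,\qquad \rho(gy,g^+)\le2\theta^{-1}e^{-|g|},
\end{equation}
and by~\eqref{move} the map $g$ is $\frac14$-Lipschitz on $D'$.

\begin{lemma}\label{divide}
Let $g_1,g_2\in\W$ be distinct, with $|g_1|\le|g_2|$ and $g_1D'\cap g_2D'\ne\emptyset$. Then $k=g_1^{-1}g_2$ belongs to $\W$, and
$$
|g_1|<|g_2|,\qquad |k|\le|g_2|-2,\qquad \rho(k^-,g_2^-)\le e^{-|k|/2}.
$$
\end{lemma}
\begin{proof}
We have $kD'\cap D'\ne\emptyset$, so $|k|>\ell$. Applying~\eqref{contract} at a common point of $g_1D'$ and $g_2D'$ gives $\rho(g_1^+,g_2^+)\le4\theta^{-1}e^{-|g_1|}$. Therefore
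$$
|k|=|g_1|+|g_2|-2(g_1^+|g_2^+)\le|g_2|-|g_1|+\ell-2 .
$$
As $|k|$ and $|g_1|$ both exceed $\ell$, the first two inequalities follow. The third holds because $d(k^-,g_2^-)=|g_1|\le|g_2|$, so that $(k^-|g_2^-)\ge|k|/2$. Finally,
$$
\rho(a,k^-)\ge\theta-2e^{-|g_2|/2}-e^{-|k|/2}\ge\theta-2e^{-|k|/2},
$$
so $k\in\W$.
\end{proof}

We now enlarge $D$. Let $U_0=D$ and
$$
U_{n+1}=D\cup\bigcup\{gU_n:\ g\in\W,\ gU_n\cap D\ne\emptyset\},\qquad U=\bigcup_nU_n .
$$
The sets $U_n$ are open and increasing. If $U_n\subset D'$, then each $gU_n$ in this union has diameter at most $r$, so $U_{n+1}\subset D'$. Thus $D\subset U\subset D'$.

\begin{lemma}\label{nice}
If $g\in\W$ and $gU\cap U\ne\emptyset$, then $gU\subset U$.
\end{lemma}
\begin{proof}
If $gU$ meets $D$, then $gU_n\subset U_{n+1}$ for all large $n$, and $gU\subset U$. In general we have $gU_m\cap U_n\ne\emptyset$ for some $m,n$, and we argue by induction on $m+n$, for all $g\in\W$ at once.

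We may suppose that $gU$ misses $D$. Then $n\ge1$, and $gU_m$ meets $g_1U_{n-1}$ for some $g_1\in\W$ with $g_1U\cap D\ne\emptyset$. In particular $g_1\ne g$ and $g_1U\subset U$. If $|g|<|g_1|$, then $k=g^{-1}g_1\in\W$ by Lemma~\ref{divide}, and $kU_{n-1}$ meets $U_m$. By induction $kU\subset U$, so $gU\supset g_1U$ meets $D$, a contradiction. Hence $|g_1|\le|g|$. Now $k=g_1^{-1}g\in\W$ and $kU_m$ meets $U_{n-1}$. By induction $kU\subset U$, so $gU\subset g_1U\subset U$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{coding}]
Let $\G$ be the set of $g\ne e$ with $g^-\in A^{3\eps}$ and $gU\cap U\ne\emptyset$. Then $\G\subset\W$. By the two lemmas, the sets $gU$, $g\in\G$, lie in $U$; and if two of them meet, then one of the two elements is strictly shorter and its set contains the other. Let $\cS$ consist of those $s\in\G$ for which $sU$ meets no $gU$ with $g\in\G$ and $|g|<|s|$. Then (i) holds. Moreover, for $g\in\G$, the shortest $s\in\G$ such that $sU$ meets $gU$ lies in $\cS$ and satisfies $gU\subset sU$.

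\smallskip
\noindent\emph{Assertion (ii):} Let $g\ne e$ be as in (ii), so that $g_0=g\in\G$. Given $g_j\in\G$, take $s\in\cS$ with $g_jU\subset sU$ as above, and put $g_{j+1}=s^{-1}g_j$. If $g_{j+1}\ne e$, then $g_{j+1}U\subset U$, and Lemma~\ref{divide} gives $\ell<|g_{j+1}|\le|g_j|-2$ and
$$
\rho(g_{j+1}^-,g^-)\le\sum_{i=1}^{j+1}e^{-|g_i|/2}\le\frac{e^{-\ell/2}}{1-e^{-1}}\le\eps .
$$
Hence $g_{j+1}\in\G$ and we can continue. Since the length drops by at least $2$ each time, the process reaches $e$. Thus $g\in\Sigma$.

\smallskip
\noindent\emph{Assertion (iii):} This holds for elements of $\cS$. Suppose that it holds for $g$, and let $s\in\cS$. By~\eqref{contract}, $\rho(a,s^+)\le\rho(a,sa)+\rho(sa,s^+)\le3\eps$, so $\rho(g^-,s^+)\ge3\theta-7\eps\ge\theta$. Since $(gs)^-=s^{-1}g^-$, formula~\eqref{move} for $s^{-1}$ gives $\rho((gs)^-,s^-)\le e^{-\ell}/\theta\le\eps$. As $s^-\in A^{3\eps}$, the assertion holds for $gs$.

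\smallskip
\noindent\emph{Assertion (iv):} Let $O=\{z\in Z:\rho(a,z)<r/2\}$. If $g^+\in O$, $g^-\in A^{2\eps}$ and $|g|$ is large, then $ga\in D$ by~\eqref{move}, and so $g\in\Sigma$ by (ii). Given $\gamma\in\Gamma$, choose a loxodromic $w$ with attracting point $\alpha\in O$ and repelling point $\omega\in A^{2\eps}$, such that $\gamma\alpha\ne\omega$. Both $g_n=w^n$ and $g_n=w^n\gamma w^n$ satisfy $g_n^+\to\alpha$ and $g_n^-\to\omega$. So both lie in $\Sigma$ for large $n$, and $\gamma$ belongs to the group generated by $\cS$.
\end{proof}

By (i), distinct words in $\cS$ represent distinct elements of $\Sigma$. We write $\cS^n$ for the set of words of length $n$, and $\tau_g(\eta)=-\log|g'(\eta)|$. By (iii), $\theta\le\rho(\eta,g^-)\le1$ for $g\in\Sigma$ and $\eta\in U$. This gives the distortion bounds
\begin{equation}\label{distortion}
e^{-|g|}\le|g'(\eta)|\le\theta^{-2}e^{-|g|},\qquad
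|\tau_g(\eta)-\tau_g(\zeta)|\le2\theta^{-1}\rho(\eta,\zeta)
\end{equation}
for all $g\in\Sigma$ and $\eta,\zeta\in U$.

\subsection{Recurrence}
From now on $\Gamma$ acts ergodically on a $\sigma$-finite measure space $(X,\mu)$, preserving $\mu\ne0$. All functions are real valued. We fix an everywhere positive function $h$ on $X$ with $\int h\,d\mu=1$.

\begin{prop}\label{recurrence}
For a coding as in Proposition~\ref{coding}, one of the following holds.
\begin{enumerate}
\item For every $f\in L_1(X,\mu)$, the series $\sum_{g\in\Sigma}e^{-\delta|g|}|f(gx)|$ converges almost everywhere.
\item The series $\sum_{g\in\Sigma}e^{-\delta|g|}h(gx)$ diverges almost everywhere, and the sets $sU$, $s\in\cS$, cover $\nu$-almost all of $U$.
\end{enumerate}
\end{prop}
We call the coding \emph{transient} in the first case and \emph{recurrent} in the second.

\begin{proof}
By~\eqref{conformal} and Proposition~\ref{coding}(i), the formula
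$$
\LL F(\eta,x)=\sum_{s\in\cS}|s'(\eta)|^\delta F(s\eta,sx)
$$
defines a positive contraction of $L_1(U\times X,\nu\times\mu)$. Its $n$th power is the same sum taken over $\cS^n$. Let $E\subset X$ be the set on which the series in (ii) diverges. By~\eqref{distortion} and Proposition~\ref{hopf}(i), applied to $F(\eta,x)=h(x)$, the conservative part of $\LL$ is $U\times E$. If $\mu(E)=0$, we obtain (i).

Suppose that $\mu(E)>0$. Then $\sum_{g\in\Sigma}e^{-\delta|g|}=\infty$, for otherwise the series in (ii) would be integrable. Let $U_*=U\setminus\bigcup_{s}sU$. The sets $gU_*$, $g\in\Sigma$, are disjoint, and $\nu(gU_*)\ge e^{-\delta|g|}\nu(U_*)$. Hence $\nu(U_*)=0$. It follows that $\sum_{g\in\cS^n}\nu(gU)=\nu(U)$ for every $n$, and so by~\eqref{distortion}
$$
\theta^{2\delta}\le\LL^n1\le\theta^{-2\delta}.
$$

It remains to show that $E$ is invariant. Since $\Sigma s\subset\Sigma$, we see that $sx\in E$ implies $x\in E$ for $s\in\cS$. For the converse, regard $\one_E$ as a function on $U\times X$ and put
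$$
G_n=\one_E\,\LL^n1,\qquad J=\one_E\,\LL(\one_{X\setminus E}).
$$
By the implication just noted, $\LL G_n$ vanishes off $U\times E$. Therefore
$$
G_{n+1}=\LL G_n+\one_E\,\LL(\one_{X\setminus E}\,\LL^n1)\ge\LL G_n+\theta^{2\delta}J .
$$
Iterating, we find $\sum_{n\ge0}\LL^nJ\le\theta^{-4\delta}$. The function $\min(J,h)$ is integrable and vanishes off the conservative part, so Proposition~\ref{hopf}(i) forces $J=0$ almost everywhere. Thus $sx\in E$ for almost every $x\in E$ and every $s\in\cS$. Since $\cS$ generates $\Gamma$, ergodicity shows that $E$ is conull.
\end{proof}

\subsection{Identification of the limit}
For a Lipschitz function $\varphi$ on $\Lambda$, for $f\in L_1(X,\mu)$ and for $(\eta,x)\in U\times X$, define the finite sums
$$
M_t(\varphi,f)(\eta,x)=\sum_{g\in\Sigma:\ \tau_g(\eta)<t}|g'(\eta)|^\delta\varphi(g\eta)f(gx).
$$
In~\cite{Buf,BS}, strict irreducibility of the transition matrix makes the limit independent of the state of the coding. Below this is achieved by the distortion bounds.

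\begin{prop}\label{local}
Suppose that the coding is recurrent. Then for almost every $(\eta,x)$, as $t\to\infty$,
$$
\frac{M_{t+1}(1,h)}{M_t(1,h)}\to1,\qquad
\frac{M_t(\varphi,f)}{M_t(1,h)}\to\frac1{\nu(U)}\int_U\varphi\,d\nu\int_Xf\,d\mu .
$$
\end{prop}
\begin{proof}
By linearity we may take $\varphi\ge1$ and $f\ge0$. Define a roof function almost everywhere on $U$ by $\tau(s\eta)=\tau_s(\eta)$ for $s\in\cS$, $\eta\in U$. Then $\tau\ge\log4>1$. Let
$$
\Omega=\{(\eta,u,x):\ \eta\in U,\ 0\le u<\tau(\eta),\ x\in X\},
$$
with the measure $d\nu\,du\,d\mu$. Let $\Phi$ be the time-one map of the semiflow which increases $u$ at unit speed, with $(s\eta,\tau_s(\eta),sx)$ identified with $(\eta,0,x)$. By~\eqref{conformal}, $\Phi$ is non-singular and its transfer operator satisfies
$$
Q^nF(\eta,u,x)=\sum_{g\in\Sigma}|g'(\eta)|^\delta F(g\eta,\tau_g(\eta)+u-n,gx),
$$
where $F$ is extended by zero outside $\Omega$. Take $F=\varphi(\eta)\one_{[0,1)}(u)f(x)$ and $H=\one_{[0,1)}(u)h(x)$. Each $g$ then contributes only for $n=\lfloor\tau_g(\eta)+u\rfloor$, so
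\begin{equation}\label{QN}
Q_NF=M_{N-u}(\varphi,f),\qquad Q_NH=M_{N-u}(1,h).
\end{equation}

Since the coding is recurrent, Proposition~\ref{chacon} applies. The sums $M_t$ increase with $t$, so we may pass from the times $N-u$ to all real times. We conclude that for almost every $(\eta,x)$ we have $M_{t+1}(1,h)/M_t(1,h)\to1$, and $M_t(\varphi,f)/M_t(1,h)$ has a finite limit $q(\eta,x)$. Call such pairs $(\eta,x)$ good. The limit in Proposition~\ref{chacon} is then $q(\eta,x)$, whatever the value of $u$. Its invariance under $\Phi$ gives
\begin{equation}\label{invariance}
q(s\eta,sx)=q(\eta,x)\quad\text{almost everywhere, for all }s\in\cS .
\end{equation}

Elements of $\Sigma$ do not increase distances in $U$, and $\log\varphi$ is Lipschitz. So by~\eqref{distortion} there is a constant $C$ such that
$$
M_t(\varphi,f)(\eta,x)\le e^{C\rho(\eta,\zeta)}M_{t+C}(\varphi,f)(\zeta,x)
$$
for all $\eta,\zeta\in U$, and likewise for $M_t(1,h)$. Hence $q(\eta,x)\le e^{2C\rho(\eta,\zeta)}q(\zeta,x)$ whenever both pairs are good. Fix $s\in\cS$. For almost every $(\eta,\zeta,x)$ and all $n$, this and~\eqref{invariance} yield
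$$
q(\eta,x)=q(s^n\eta,s^nx)\le e^{2C4^{-n}}q(s^n\zeta,s^nx)=e^{2C4^{-n}}q(\zeta,x).
$$
Letting $n\to\infty$, we see that $q$ is a function of $x$ alone. By~\eqref{invariance} and Proposition~\ref{coding}(iv) it is $\Gamma$-invariant, and so constant. The identity $\int qH=\int F$ gives its value.
\end{proof}

\subsection{From the semigroup to the group}
For a function $f$ on $X$ put
$$
S_Rf(x)=\sum_{g\in\Gamma:\ |g|\le R}e^{-\delta|g|}f(gx),\qquad P_R=\sum_{g\in\Gamma:\ |g|\le R}e^{-\delta|g|}.
$$
The symbols $O$ and $o$ refer to $R\to\infty$ with $x$ fixed.

\begin{prop}\label{global}
Let $f\in L_1(X,\mu)$. For almost every $x$ the following hold.
\begin{enumerate}
\item $S_R|f|=O(S_Rh)$, and $S_{R+C}|f|-S_{R-C}|f|=o(S_Rh)$ for every $C>0$.
\item If $\int f\,d\mu=0$ and $S_Rh(x)\to\infty$, then for every continuous $\Psi$ on $Z\times Z$,
$$
\sum_{|g|\le R}e^{-\delta|g|}\Psi(g^+,g^-)f(gx)=o(S_Rh).
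$$
\end{enumerate}
\end{prop}

\begin{proof}
Consider a coding built from $a$, $A$ and $\eps$. By minimality, $\Lambda$ is covered by finitely many sets $\gamma_iU$ with $\gamma_i\in\Gamma$. The points $(\gamma_i^{-1}g)^-$ and $g^-$ are at distance $|\gamma_i|$ in $Y$, so $\rho((\gamma_i^{-1}g)^-,g^-)\le e^{|\gamma_i|-|g|}$. By Proposition~\ref{coding}(ii) and (iii), all but finitely many $g\in\Gamma$ therefore satisfy, for every $i$ and every $\eta\in U$,
\begin{equation}\label{sandwich}
g^-\in A^{\eps}\ \text{and}\ g\eta\in\gamma_iU\quad\Longrightarrow\quad g\in\gamma_i\Sigma\quad\Longrightarrow\quad g^-\in A^{5\eps}.
\end{equation}

\smallskip
\noindent\emph{Assertion (i):} First restrict the sums of $|f|$ to $g\in\Sigma$. If the coding is transient, both estimates are clear, since $S_Rh\ge h>0$. If it is recurrent, then~\eqref{distortion} gives $M_{R-2\log(1/\theta)}(1,h)\le\theta^{-2\delta}S_Rh$. Both estimates now follow from~\eqref{distortion} and Proposition~\ref{local}, applied to $M_t(1,|f|)$ at a typical $\eta$.

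By Lemma~\ref{free} we can choose distinct points $a_1,a_2\in\Lambda$ with trivial stabilisers. Write $\Lambda=A_1\cup A_2$ with $A_j$ closed and $a_j\notin A_j$, and let $\Sigma_1,\Sigma_2$ be the semigroups of corresponding codings. All but finitely many $g$ have $g^-\in A_1^\eps\cup A_2^\eps$. So by~\eqref{sandwich} there is a finite set $\Gamma_*\subset\Gamma$ with
\begin{equation}\label{cover}
\Gamma=\Gamma_*\Sigma_1\cup\Gamma_*\Sigma_2 .
\end{equation}
Applying the restricted estimates to the functions $f\circ\gamma$, $\gamma\in\Gamma_*$, proves (i).

\smallskip
\noindent\emph{Assertion (ii):} Return to a general coding. Take a Lipschitz partition of unity $(\chi_i)$ on $\Lambda$ subordinate to $(\gamma_iU)$, and a Lipschitz function $\psi\ge0$ on $\Lambda$, extended to a non-negative continuous function on $Z$. For $\eta\in U$ set
$$
w(g)=\sum_i\chi_i(g\eta)\one_{\gamma_i\Sigma}(g),\qquad \varphi_i=|\gamma_i'|^\delta\cdot(\chi_i\psi)\circ\gamma_i .
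$$
The functions $\varphi_i$ are Lipschitz. Write $g=\gamma_i\sigma$ with $\sigma\in\Sigma$ and use the chain rule. Since $|\gamma_i\sigma|-\tau_\sigma(\eta)$ is bounded, assertion (i) gives
$$
\sum_{|g|\le R}w(g)|g'(\eta)|^\delta\psi(g\eta)f(gx)=\sum_iM_R(\varphi_i,f\circ\gamma_i)(\eta,x)+o(S_Rh).
$$
In the transient case the sums on the right are bounded. In the recurrent case they are $o(S_Rh)$ by Proposition~\ref{local}, because $\int f\circ\gamma_i\,d\mu=0$. So for almost every $x$ with $S_Rh(x)\to\infty$ there is an $\eta\in U$ such that
\begin{equation}\label{weighted}
\sum_{|g|\le R}w(g)|g'(\eta)|^\delta\psi(g\eta)f(gx)=o(S_Rh).
\end{equation}

We use this for countably many choices of the data. The point $a$ is $a_1$ or $a_2$. The set $A$ is any finite union, not containing $a$, of closed balls in $\Lambda$ with rational radii and centres in a fixed countable dense set. The number $\eps$ is rational, and $\psi$ runs through a countable set of Lipschitz functions dense among the non-negative continuous functions on $\Lambda$. Fix an $x$ with $S_Rh(x)\to\infty$ for which (i) holds, and~\eqref{weighted} holds for all these choices.

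Let $f_1$ and $f_2$ be the positive and negative parts of $f$. Let $m_j^R$ be the measure on $Z\times Z$ which places mass $e^{-\delta|g|}f_j(gx)/S_Rh(x)$ at $(g^+,g^-)$ for each $g$ with $|g|\le R$. By (i) these measures have bounded total mass. Suppose that $m_1^R\to m_1$ and $m_2^R\to m_2$ weakly along a sequence $R\to\infty$. It suffices to show that $m_1=m_2$. Both limits are carried by $\Lambda\times\Lambda$, since $S_Rh\to\infty$.

Put $k(y,z)=\psi(y)\rho(a,z)^{-2\delta}$. By~\eqref{sandwich}, with finitely many exceptions,
$$
\one_{A^\eps}(g^-)\le w(g)\le\one_{A^{5\eps}}(g^-).
$$
If $g^-\in A^{5\eps}$, then $\rho(\eta,g^-)$ and $\rho(a,g^-)$ are at least $\theta$ and differ by at most $2\eps$. For such $g$, formula~\eqref{move} also shows that $\psi(g\eta)-\psi(g^+)\to0$ as $|g|\to\infty$. Passing to the limit in~\eqref{weighted}, we obtain
$$
\int_{Z\times A}k\,dm_1\le(1+2\eps/\theta)^{4\delta}\int_{Z\times A^{6\eps}}k\,dm_2 ,
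$$
and the same with $m_1$ and $m_2$ interchanged. Letting $\eps\to0$ gives $\int_{Z\times A}k\,dm_1=\int_{Z\times A}k\,dm_2$. By approximation this holds for all continuous $\psi$ and all compact $A\subset\Lambda\setminus\{a\}$. Hence $m_1$ and $m_2$ agree on $\Lambda\times(\Lambda\setminus\{a\})$. Since this is true for both $a_1$ and $a_2$, we have $m_1=m_2$.
\end{proof}

\subsubsection{The maximal inequality}

\begin{prop}\label{maximal}
Suppose that $\mu(X)=1$. There is a constant $C$, independent of the action, such that for all $f\in L_1(X,\mu)$ and $t>0$,
$$
\mu\Big\{\sup_{R\ge0}P_R^{-1}S_R|f|>t\Big\}\le\frac Ct\|f\|_1 .
$$
\end{prop}
\begin{proof}
Take $h=1$ and $f\ge0$. Proposition~\ref{global}(i) shows that $P_{R+c}/P_R$ is bounded for each fixed $c$. By~\eqref{cover} it is therefore enough to estimate
$$
f^*(x)=\sup_{R\ge0}\frac1{P_R}\sum_{g\in\Sigma,\ |g|\le R}e^{-\delta|g|}f(gx)
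$$
for a single coding. If the coding is transient, then $\|f^*\|_1\le\|f\|_1\sum_{g\in\Sigma}e^{-\delta|g|}$, and the last series converges.

If it is recurrent, use~\eqref{QN} with $\varphi=1$. Given $R$ and $u\in[0,1)$, choose $N$ with $R<N-u\le R+1$. By~\eqref{distortion}, the sum in the definition of $f^*$ is at most $Q_NF(\eta,u,x)$, while $Q_NH(\eta,u,x)\le C_1P_R$ for a constant $C_1$ depending only on the coding. Thus $f^*(x)\le C_1\sup_NQ_NF/Q_NH$ almost everywhere on $U\times[0,1)\times X$. Now apply Proposition~\ref{hopf}(ii).
\end{proof}

\subsubsection{Removing the faithfulness assumption}\label{sec:kernel}
Propositions~\ref{global} and~\ref{maximal} are unaffected by a change of basepoint. Indeed, let $o_1$ be another basepoint. The function $b(z)=d(o_1,z)-d(o,z)$ extends continuously to $Z$, and
$$
d(o_1,go_1)-|g|-b(g^+)-b(g^-)\to0\qquad\text{as }|g|\to\infty .
$$
Also $\rho(g^{\pm1}o_1,g^\pm)\to0$. So the weights change by a bounded factor, which in the limit is absorbed into $\Psi$. The range of summation changes within a shell of bounded width, which is controlled by Proposition~\ref{global}(i).

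Now let $K$ be the kernel of the action of $\Gamma$ on $\Lambda$. It is a finite normal subgroup, so its fixed set $Y^K$ is a non-empty, closed, convex and $\Gamma$-invariant subset of $Y$. Take $o\in Y^K$. Then $|g|$ and $g^\pm$ depend only on the coset $gK$, and our sums do not change if $f$ and $h$ are replaced by their averages over $K$. The group $\Gamma/K$ acts discretely on $Y^K$, faithfully on its limit set, and ergodically on the $\sigma$-algebra of $K$-invariant subsets of $X$. The two propositions for $\Gamma/K$ therefore give them for $\Gamma$.

\subsection{Uniform averages over balls}\label{sec:balls}
For a Fuchsian group of finite covolume, the uniform averages over the balls $\{|g|\le R\}$ satisfy the pointwise ergodic theorem in $L_p$, $p>1$, see~\cite{GN}. This does not extend to all groups of divergence type.

\begin{prop}\label{balls}
There exist a Fuchsian group $\Gamma$ of divergence type and a homomorphism $\chi\colon\Gamma\to\{\pm1\}$ whose uniform average over $\{|g|\le R\}$ has upper limit $1$ and lower limit $-1$ as $R\to\infty$.
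\end{prop}
\begin{proof}
Take $Y=\DD$ and $o=0$. For a rotation $s$ of order two not fixing $o$, let $I_s$ be the closed arc at infinity of the half plane $\{z:d(z,so)\le d(z,o)\}$. Its length is comparable to $e^{-|s|/2}$. If $c_s$ is its midpoint, then $\rho(z,c_s)\le2\rho(z,so)$, and so
\begin{equation}\label{halfturn}
|s'(z)|\le4e^{-|s|}\rho(z,c_s)^{-2}\qquad(z\in\partial\DD).
\end{equation}
Rotations with pairwise disjoint arcs generate a free product of groups of order two, and a reduced word beginning with $s$ carries $o$ into the half plane of $s$. It follows that $|g|$ strictly increases when a reduced word $g$ is extended by a letter on the left, and hence also on the right. Finitely many such rotations generate a convex cocompact group, which is of divergence type~\cite{Sul}.

Let $\Gamma_0$ be generated by three rotations whose arcs are so short that $\delta(\Gamma_0)<t_0=1/2$. Fix pairwise disjoint closed arcs $J_1,J_2,\ldots$ which avoid these three arcs. Suppose that $\Gamma_{k-1}$ has been constructed, with $\delta(\Gamma_{k-1})<t_{k-1}$. Choose
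$$
\delta(\Gamma_{k-1})<\alpha<t_k<t_{k-1}\qquad\text{with}\qquad\sum_{g\in\Gamma_{k-1}}e^{-t_k|g|}\ge k .
$$
Let $\T_k$ consist of $N=\lfloor e^{\alpha R}\rfloor$ rotations with $|s|=R$, the points $c_s$ being evenly spaced in the middle third of $J_k$. Since $\alpha<1/2$, for large $R$ their arcs lie in $J_k$ and are much shorter than the spacing. Let $\Gamma_k$ be generated by $\Gamma_{k-1}$ and $\T_k$.

We claim that $\delta(\Gamma_k)<t_k$ for large $R$. Write $t=t_k$, and let $C$ denote constants independent of $R$. The arc $J_k$ is at positive $\rho$-distance from $\Gamma_{k-1}o$, so $\sum_{g\in\Gamma_{k-1}}|g'|^t\le C$ on $J_k$. Non-trivial elements of $\Gamma_{k-1}$ move $J_k$ off itself. By~\eqref{halfturn}, $\sum_{s\in\T_k}|s'(z)|^t\le CNe^{-tR}$ when $z$ is not interior to $J_k$. If $z\in I_{s_0}$ with $s_0\in\T_k$, then since $t<1/2$,
$$
\sum_{s\in\T_k,\ s\ne s_0}|s'(z)|^t\le Ce^{-tR}\sum_{j=1}^N(j/N)^{-2t}\le CNe^{-tR}.
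$$
Let $\zeta$ be an endpoint of $J_k$. By the chain rule, the reduced words with exactly $n$ letters from $\T_k$ contribute at most $C(CNe^{-tR})^n$ to $\sum_{g\in\Gamma_k}|g'(\zeta)|^t$. Since $\alpha<t$, this series converges for large $R$. As $|g'(\zeta)|\ge e^{-|g|}$ and $\Gamma_k$ is of divergence type, the claim follows. Fix such an $R=R_k$, exceeding the previous radius by at least $1$, and so large that at most $N/k$ elements of $\Gamma_{k-1}$ have $|g|\le R_k$.

Put $\Gamma=\bigcup_k\Gamma_k$. Its ball of radius $R_k$ consists of $\T_k$ and the ball of radius $R_k$ in $\Gamma_{k-1}$. In particular $\Gamma$ is discrete. A weak limit of the Patterson measures of the $\Gamma_k$ satisfies~\eqref{conformal} for $\Gamma$ with exponent $\lim\delta(\Gamma_k)$, and such an exponent is at least $\delta(\Gamma)$ by~\cite{Sul}. Hence $\delta(\Gamma)\le t_k$ for all $k$. The Poincar\'e series of $\Gamma$ at $\delta(\Gamma)$ is therefore at least $k$ for all $k$, so it diverges. Finally, let $\chi$ be $1$ on $\Gamma_0$ and $(-1)^k$ on $\T_k$. Its average over the ball of radius $R_k$ is within $2/k$ of $(-1)^k$.
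\end{proof}

\subsection{Ergodic Theorems for Groups of Divergence Type}\label{sec:final}
Let $\Gamma$ be any non-elementary discrete group of isometries of a proper CAT$(-1)$ space, with finite critical exponent $\delta$. Fix any basepoint $o$, and recall that $|g|=d(o,go)$ and
$$
S_Rf(x)=\sum_{|g|\le R}e^{-\delta|g|}f(gx),\qquad P_R=\sum_{|g|\le R}e^{-\delta|g|}.
$$

\begin{introthm}\label{ratio}
For an ergodic measure-preserving action of $\Gamma$ on a non-zero $\sigma$-finite measure space $(X,\mu)$, exactly one of the following holds.
\begin{enumerate}
\item For every $f\in L_1(X,\mu)$, the series $\sum_{g\in\Gamma}e^{-\delta|g|}|f(gx)|$ converges almost everywhere.
\item For all $f,f_0\in L_1(X,\mu)$ with $\int f_0\,d\mu>0$, we have almost everywhere
$$
S_Rf_0\to\infty\qquad\text{and}\qquad\frac{S_Rf}{S_Rf_0}\to\frac{\int_Xf\,d\mu}{\int_Xf_0\,d\mu}\qquad\text{as }R\to\infty .
$$
\end{enumerate}
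\end{introthm}
\begin{proof}
The set on which $S_Rh\to\infty$ is $\Gamma$-invariant, so it is null or conull. If it is null, Proposition~\ref{global}(i) gives the first alternative. If it is conull, apply Proposition~\ref{global}(ii) with $\Psi=1$ to the function $f-h\int f\,d\mu$. This gives $S_Rf/S_Rh\to\int f\,d\mu$ almost everywhere. The same holds for $f_0$, and the second alternative follows.
\end{proof}

For example, the second alternative holds for the action on $\Gamma/\Gamma'$ whenever the Poincar\'e series of the subgroup $\Gamma'$ diverges at $\delta(\Gamma)$. Any two cosets of $\Gamma'$ then carry asymptotically equal weight.

\begin{introthm}\label{pointwise}
The group $\Gamma$ is of divergence type if and only if, for every ergodic measure-preserving action on a probability space $(X,\mu)$ and every $f\in L_1(X,\mu)$,
$$
\frac1{P_R}\sum_{|g|\le R}e^{-\delta|g|}f(gx)\to\int_Xf\,d\mu
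$$
almost everywhere as $R\to\infty$. In this case the convergence also holds in $L_1(X,\mu)$, and the maximal function of these averages is of weak type $(1,1)$.
\end{introthm}
\begin{proof}
Let $\Gamma$ be of divergence type. The first alternative of Theorem~\ref{ratio} fails for $f=1$, so the second, with $f_0=1$, gives convergence almost everywhere. Convergence in $L_1$ follows for bounded $f$ by dominated convergence, and then for all $f$ because the averages are contractions of $L_1$. The maximal inequality is Proposition~\ref{maximal}.

Suppose instead that $P_\infty=\lim P_R$ is finite. Consider the Bernoulli shift on $\{\pm1\}^\Gamma$ with the uniform product measure, and let $f$ be the coordinate at $e$. The averages converge to a function of variance $P_\infty^{-2}\sum_ge^{-2\delta|g|}>0$, which is not constant.
\end{proof}

\begin{remark}
{\rm These averages are weighted Ces\`aro means of ball averages. Let $N(r)$ be the number of $g$ with $|g|\le r$, and let $\beta_rf$ be the uniform average of $f(gx)$ over these elements. Then
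$$
\delta\int_0^Re^{-\delta r}N(r)\,\beta_rf\,dr=S_Rf-e^{-\delta R}N(R)\,\beta_Rf .
$$
For every $C>0$, the last term is bounded in absolute value by $e^{-\delta C}S_R|f|+S_R|f|-S_{R-C}|f|$. On a probability space it is therefore $o(P_R)$, by Proposition~\ref{global}(i). So if $e^{-\delta r}N(r)$ has a finite positive limit, Theorem~\ref{pointwise} gives $R^{-1}\int_0^R\beta_rf\,dr\to\int f\,d\mu$ almost everywhere, for every $f\in L_1(X,\mu)$.}
\end{remark}

A Fuchsian group has $\delta\le1$. The groups of Theorem~\ref{surfaces} thus have $\delta=1$ and are of divergence type, so that theorem follows from Theorem~\ref{pointwise}.

\end{document}
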